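\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\Gap}{\operatorname{Gap}}

\begin{document}

\title[Linear Complexity Techniques for the PBE]
{Linear Complexity Solution Techniques for the Poisson-Boltzmann Equation with Arbitrary Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cost of solving finite element discretizations of the nonlinear Poisson-Boltzmann equation (PBE). We construct a deterministic multilevel algorithm that halves the duality gap of any approximate solution in $O(N)$ operations, setup included, on every shape-regular mesh with $N$ elements. The constant is independent of the dielectric coefficient, the geometry of the molecule, the ionic strength, the charges, the grading of the mesh, and the initial guess. The nonlinear term is discretized by nodal quadrature, and it may be replaced by any convex nodal nonlinearity for which scalar level sets can be computed. To our knowledge, the result is new in three dimensions even for linear diffusion equations with arbitrary scalar coefficient. The proof combines a linear-time hierarchy of mesh separators, local graph sparsification, and a comparison argument that allows almost all of the nonlinearity to be compressed before it is passed to a coarser level.
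\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The Poisson-Boltzmann equation (PBE) is the standard continuum model for the electrostatic potential of a molecule in an ionic solvent. Its dielectric coefficient jumps across a very irregular surface, and its nonlinearity is exponential. Chen, Holst, and Xu~\cite{CHX} developed a solution and approximation theory for a regularized form of the equation. Holst, McCammon, Yu, Zhou, and Zhu~\cite{HMYZZ} gave a stable regularization and proved contraction of an adaptive finite element method, assuming that every discrete problem is solved exactly. In Section~3 of that article they list four questions about the discrete solution. The last, which they do not pursue, is whether it can be computed in linear or nearly linear time and space. They single out the discontinuous coefficients as the difficulty. A full answer has to address three points:
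\begin{enumerate}
\item Can the cost be $O(N)$ on an arbitrary graded mesh with $N$ elements?
\item Can the constant be independent of the dielectric coefficient, whatever the size and the geometry of its jumps?
\item Can it also be independent of the strength of the nonlinearity and of the initial guess?
\end{enumerate}

Inexact Newton-multigrid methods for the PBE work well in practice~\cite{HS}, but the available theory covers only parts of this list. For linear problems, Xu and Zhu~\cite{XZ} proved nearly uniform convergence of multigrid-preconditioned conjugate gradients when the jumps are resolved by the coarsest mesh. Brunner, Praetorius, and Streitberger~\cite{BPS} proved optimal complexity of an adaptive method for semilinear problems. They require polynomial growth, and their constants depend on the ellipticity and Lipschitz bounds. Park~\cite{Pa} showed that Schwarz methods converge at a rate independent of the nonlinearity, given solvers for the nonlinear local and coarse problems. For the limiting case of obstacle problems, see~\cite{GK,BF}.

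Bounds that hold for all coefficients come from graph algorithms. Spielman and Teng~\cite{ST} solved Laplacian systems in nearly linear time, and this extends to finite element matrices~\cite{BHV}. Jambulapati and Sidford~\cite{JS} reduced the overhead to a power of $\log\log N$ with a randomized method. Koutis and Miller~\cite{KM} obtained linear work for planar graphs. For nonlinear problems the closest result is due to Chen, Peng, and Wang~\cite{CPW}. Their randomized algorithm solves obstacle problems on graphs, and a class of piecewise quadratic generalizations, in time $O(N\log^8N\log(1/\delta))$ for accuracy $\delta$.

In this article we answer all three questions affirmatively, in every dimension and with a deterministic algorithm (Theorem~\ref{thm:main}). The outer structure follows~\cite{CPW}. We precondition by a small graph with trees attached, accelerate as in algebraic multilevel iteration~\cite{AV}, and eliminate the trees. As in~\cite{KM}, the preconditioner is built separately on the pieces of a partition of the mesh. Two further ingredients remove the logarithms. The first is a linear-time construction of separators at all the required scales of a graded mesh. The second is a way to compress nonlinear terms. The compression in~\cite{CPW} needs $O(\log N)$ pieces per vertex, because the size of the correction at a vertex is not known in advance. We show that three trial solves, certified by duality, allow all but a small fraction of the terms to be replaced by tables whose length does not depend on $N$.

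The result has three limitations. Operations are counted in exact real arithmetic. The constant is very large, so this is a complexity theorem and we do not propose the algorithm for computation as it stands. Finally, independence of the nonlinearity is proved for nodal quadrature. With exact integration we obtain a constant that depends on a bound for the potential, although still not on the coefficients.

Section~\ref{sec:pbe} introduces the discrete problem, the error measure, and the admissible nonlinearities. Section~\ref{sec:chain} constructs a hierarchy of graphs from the mesh and the coefficients. Section~\ref{sec:solver} establishes three reductions for nonlinear problems and combines them into the main result. A summary is given in Section~\ref{sec:summary}.

\section{The Poisson-Boltzmann Equation (PBE)}
\label{sec:pbe}

The regularized PBE of~\cite{HMYZZ} asks for $u\in u_D+H^1_0(\Omega)$ such that
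\begin{equation}\label{eq:rpbe}
(\epsilon\nabla u,\nabla v)+(\kappa^2\sinh u,v)=\langle g_\Gamma,v\rangle_\Gamma
\qquad\forall v\in H^1_0(\Omega).
\end{equation}
Here $\epsilon>0$ is the dielectric coefficient, $\kappa\ge0$ is the modified Debye-H\"uckel parameter, $u_D$ carries the boundary values, and $g_\Gamma$ represents the fixed charges through a source on the molecular surface $\Gamma$.

\subsection{The Discrete Problem}

Let $\Omega\subset\R^d$, $d\ge1$, be a bounded connected polyhedral domain. Let $\cT$ be a conforming simplicial mesh of $\Omega$ with $N$ elements, given with its adjacency lists. We write $h_T$ and $x_T$ for the diameter and the barycenter of $T$.

\smallskip\noindent{\bf Assumption A1.} {\em There is $c_1>0$ such that $B(x_T,c_1h_T)\subset T$ for all $T$, and $c_1h_T\le h_{T'}$ whenever $T$ and $T'$ touch.}\smallskip

This is shape regularity. It puts no restriction on grading, and it does not require nonobtuse angles. Let $V_h$ be the Lagrange space of a fixed degree, with zero values at a nonempty set of Dirichlet nodes. Let $a=\sum_Ta_T$ be a symmetric bilinear form on $V_h$ with stiffness matrix $A$.

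\smallskip\noindent{\bf Assumption A2.} {\em There are $c_2>0$ and given numbers $\epsilon_T>0$, $\mu_T\ge0$ such that, for all $T$ and $v\in V_h$,}
\[
c_2\,a_T(v,v)\le\epsilon_T\|\nabla v\|_{2,T}^2+\mu_T\|v\|_{2,T}^2\le c_2^{-1}a_T(v,v).
\]

No relation between the values on different elements is assumed. For linear elements, every positive integrable scalar $\epsilon$ satisfies A2 with $c_2=1$ and $\epsilon_T$ its mean over $T$. In particular, the mesh need not resolve $\Gamma$.

We identify $V_h$ with the space of nodal vectors and minimize
\begin{equation}\label{eq:energy}
E(x)=q(x)+\sum_{i=1}^n\varphi_i(x_{(i)}),\qquad q(x)=\tfrac12x^TAx-f^Tx .
\end{equation}
Each $\varphi_i:\R\to(-\infty,\infty]$ is a closed proper convex function, which we call an {\em atom}. It is attached to one node, and $x_{(i)}$ is the value of $x$ at that node. A node may carry several atoms. We refer to $(A,f,\varphi)$ as a {\em problem}, and use this word for any positive definite matrix $A$.

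To discretize \eqref{eq:rpbe} we take linear elements, a discrete $u_D$, and vertex quadrature for the nonlinear term. If $\psi_z$ is the hat function of the node $z$ and $m_z=\int\kappa^2\psi_z$, this gives \eqref{eq:energy} for $u_h-u_D$ with the two atoms
\begin{equation}\label{eq:atoms}
t\mapsto\tfrac12m_z\,e^{\pm(u_D(z)+t)}
\end{equation}
at each node $z$ with $m_z>0$. A general electrolyte has one exponential atom per ion species and node. An obstacle corresponds to the indicator function of a half line.

We count arithmetic operations, comparisons, square roots, exponentials, logarithms, and operations on indices at unit cost. Constants hidden in $\lesssim$, $\simeq$, and $O(\cdot)$ depend only on $d$, the degree, $c_1$, $c_2$, and the constant $C_\varphi$ defined below.

\subsection{Certified Approximations}

A {\em certified pair} $(x,\ell)$ consists of a vector with $E(x)<\infty$ and affine functions $\ell_i\le\varphi_i$. Let $D(\ell)$ be the minimum of \eqref{eq:energy} when every $\varphi_i$ is replaced by $\ell_i$. Let $\lambda$ be the vector whose entry at a node is the sum of the slopes of the $\ell_i$ attached there. With $|y|_A^2=y^TAy$, we define
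\begin{equation}\label{eq:gap}
\Gap(x,\ell):=E(x)-D(\ell)=\tfrac12|Ax-f+\lambda|_{A^{-1}}^2+\sum_i(\varphi_i-\ell_i)(x_{(i)}).
\end{equation}
If $x^*$ is the minimizer of $E$, then
\begin{equation}\label{eq:errbound}
\tfrac12|x-x^*|_A^2\le E(x)-E(x^*)\le\Gap(x,\ell).
\end{equation}
For smooth atoms any $x$ is certified by the tangents at $x$, and the gap is then half the squared dual norm of the residual. Duality gaps were used for error control in the PBE in~\cite{KNR}.

A {\em halving step} takes a certified pair and a number $\Delta>0$ with $\Delta\ge\Gap$, and returns a certified pair with $\Gap\le\Delta/2$.

\subsection{Tables for the Nonlinearity}

Let $R\ge1$ be an integer, let $\tau>0$, and let $\ell\le\varphi$ be affine with $(\varphi-\ell)(t_0)\le R\tau$ at a given point $t_0$. A {\em table} for these data is a closed convex piecewise affine function $p$, possibly equal to $+\infty$ outside an interval, together with a closed interval $J\ni t_0$, such that:
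\begin{itemize}
\item[(T1)] $\ell\le p\le\varphi$ on $\R$, and $\varphi\le p+\tau$ on $J$;
\item[(T2)] on each component of $\R\setminus J$, either $p=+\infty$, or $p$ is affine and $p\ge\ell+R\tau$.
\end{itemize}

\smallskip\noindent{\bf Assumption A3.} {\em Each atom can be evaluated in $C_\varphi$ operations. For all data as above, a table with at most $C_\varphi R$ pieces can be computed in $C_\varphi R^2$ operations.}\smallskip

This assumption restricts neither the growth nor the smoothness of the atoms.

\begin{lemma}[Construction of Tables]\label{lem:tables}
\leavevmode
\begin{enumerate}
\item[(a)] For any closed proper convex $\varphi$, a table with $O(R)$ pieces can be computed from $R+1$ intervals $\{\varphi\le\ell+s\}$, two values of $\varphi$, and $O(R^2)$ further operations.
\item[(b)] The functions $me^{kt}$, with $m>0$ and $k\ne0$, satisfy A3 with an absolute constant.
\end{enumerate}
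\end{lemma}

\begin{proof}
(a) We may assume $\ell=0$. Put $J_j=\{\varphi\le j\tau\}$ and $J=J_{R+1}$. The closed convex hull of the sets $J_j\times[j\tau,\infty)$, $1\le j\le R+1$, is the epigraph of a piecewise affine function $w$ on $J$ with $O(R)$ pieces. It satisfies $\max(\varphi,\tau)\le w\le\varphi+\tau$. Set $p=w-\tau$ on $J$.

Suppose $J$ has a finite right endpoint $b$. If $\varphi(b)<(R+1)\tau$, then $\varphi=+\infty$ beyond $b$, and we set $p=+\infty$ there. Otherwise $w(b)=\varphi(b)=(R+1)\tau$. The last slope of $w$ is then positive, because $w(t_0)\le R\tau$. It is at most the left derivative of $\varphi$ at $b$, because $w\ge\varphi$. We continue $p$ with this slope. The left endpoint is treated in the same way.

(b) By scaling, $k=1$. The slope $\lambda$ of $\ell$ is nonnegative. If $\lambda=0$, part (a) applies. Otherwise, after a translation in $t$,
\[
\varphi-\ell=\lambda b(t)+c,\qquad b(t)=e^t-1-t,\quad c\ge0 .
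\]
The functions $r\mapsto b(-r)$ and $r\mapsto b(\log(1+r))$ vanish at $0$, and for $r\ge0$ their derivatives lie between $r/(1+r)$ and $\min(r,1)$. Put $Y=R\tau/\lambda$ and $r_*=2(Y+\sqrt Y)$. Then
\[
\frac{r_*^2}{2(1+r_*)}>Y,\qquad r_*\min(r_*,1)\le16Y .
\]
Take the points $-r_j$ and $\log(1+r_j)$, where $r_j=jr_*/(16R)$ and $0\le j\le16R$. Between consecutive points $\lambda b$ varies by at most $\tau$, and at the two extreme points it exceeds $R\tau$. Let $J$ be the interval between the extreme points, and let $p$ be the maximum of the tangents of $\varphi$ at all the points. Then (T1) and (T2) hold.
\end{proof}

\section{A Multilevel Hierarchy for Arbitrary Coefficients}
\label{sec:chain}

We identify a graph $G$ having positive edge weights with its quadratic form $G(x)=\sum_{e=uv}w_e(x_u-x_v)^2$. We write $G\preceq H$ for the inequality between forms, and $|G|$ for the number of edges.

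Let $o$ be a {\em ground} vertex at which all vectors vanish, and identify the Dirichlet nodes with $o$. For each element $T$, join all pairs of its nodes by edges of weight $\epsilon_Th_T^{d-2}$. If $\mu_T>0$, also join each of its nodes to $o$ with weight $\mu_Th_T^d$. Loops are discarded. By A1, A2, and equivalence of norms on the reference element, a fixed multiple $G_0$ of this graph satisfies
\begin{equation}\label{eq:G0}
A\preceq G_0\preceq CA,\qquad|G_0|\lesssim N .
\end{equation}
The graph $G_0$ is connected. We coarsen it in a way that is uniform in the weights.

\subsection{Separators in Linear Time}

Small geometric separators for meshes are classical~\cite{MTTV}. We need them at an unbounded number of scales, for a total cost of $O(N)$.

Scale $\Omega$ so that $\Omega\subset[0,1)^d$ and $\operatorname{diam}\Omega\ge1/2$. A {\em cube} is a half-open dyadic subcube $Q$ of $[0,1)^d$. Its side is $s(Q)$, and $KQ$ is its concentric dilation by the factor $K$. By A1,
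\begin{equation}\label{eq:bary}
|x_T-x_{T'}|\ge c_1h_T\ \text{ if }T\ne T',\qquad
|x_T-x_{T'}|\lesssim h_T\ \text{ if $T$ and $T'$ touch}.
\end{equation}

\begin{lemma}[Counting Cubes]\label{lem:count}
Let $Y$ be a finite set and $K\ge1$. The number of cubes $Q$ such that $KQ$ contains two points of $Y$ at distance at least $s(Q)/K$ is at most $C(K,d)\,\#Y$.
\end{lemma}

\begin{proof}
Order $Y$ so that each $y_j$ is a point farthest from $\{y_1,\dots,y_{j-1}\}$. Let $r_j$ be its distance from that set, with $r_1=\infty$. The $r_j$ are nonincreasing. Let $Q$ be a cube as in the statement, with side $s$. Every point of $Y$ is within $s/(3K)$ of the set $\{y_j:r_j>s/(3K)\}$. Hence this set contains two distinct points $y_i,y_j$, $i<j$, within $s/(3K)$ of $KQ$. Then $s/(3K)<r_j\le|y_i-y_j|\le C(K,d)s$. So $Q$ has side comparable to $r_j$ and lies within a bounded multiple of $r_j$ from $y_j$. There are boundedly many such cubes for each $j$.
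\end{proof}

\begin{lemma}[Separators]\label{lem:sep}
After $O(N)$ operations of preprocessing, the following holds for each integer $q\ge q_0$, where $q_0=O(1)$. In $O(1+2^{-q}N)$ operations one can compute a set $\widetilde\cS_q\subset\cT$ with $\#\widetilde\cS_q\lesssim2^{-q}N$ such that every connected component of $\cT\setminus\widetilde\cS_q$ has $\lesssim2^{(d+1)q}$ elements. Here two elements are adjacent if they touch.
\end{lemma}

\begin{proof}
{\em Step 1: a tree of cubes.} We build a balanced tree in the sense of~\cite{BEG}. Before a cube $Q$ is split into its $2^d$ children, all cubes of its size in $5Q$ are created and linked to it. This may force recursive splits of larger cubes. We traverse the mesh through touching elements. For each $T$ we split until $x_T$ lies in a cube of side at most $c_1h_T/(10\sqrt d)$. By A1 and \eqref{eq:bary}, the cube for $T$ is reached from that of a touching element in $O(1)$ moves up, sideways, and down. The cost is therefore $O(N)$ plus a constant times the number of split cubes.

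Every split cube, of side $s$, lies within $O(s)$ of a barycenter $x_T$ with $h_T\lesssim s$. For forced splits this follows by summing a geometric series. By \eqref{eq:bary}, all elements with barycenter within $s$ of $x_T$ have diameter $\lesssim s$. Following a chain of touching elements, we therefore find a barycenter at distance between $s$ and $Cs$ from $x_T$, unless $s\gtrsim1$. By Lemma~\ref{lem:count}, the tree has $O(N)$ cubes.

Every leaf contains at most one barycenter. Every cube $Q$ with two barycenters in $5Q$ belongs to the tree. Number the barycenters in depth-first order, so that those in any cube form a run of consecutive numbers. Store this run with each cube of the tree. A cube that is not stored lies inside a leaf and is handled directly.

{\em Step 2: active cubes.} Put $M=2^{(d+1)q}$. If $M\ge N$, take $\widetilde\cS_q=\emptyset$. Otherwise let $Z$ be the set of barycenters whose number is divisible by $M$. We use the following observation.
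\begin{itemize}
\item[$(*)$] A union of $O(1)$ cubes, minus another such union, consists of $O(1)$ runs. If it contains at most one point of $Z$, it contains $\lesssim M$ barycenters.
\end{itemize}
Call $Q$ {\em active} if $5Q$ contains two points of $Z$ lying in cubes of side $s(Q)/64$ that do not touch. By Lemma~\ref{lem:count} there are $\lesssim N/M$ active cubes.

One pass up the tree finds, for each cube, the largest power of two that divides the number of one of its barycenters. From these values we obtain, in $O(1)$ operations per cube, the largest $q$ for which the cube is active. Sorting the cubes into buckets by this value completes the preprocessing. The active cubes for a given $q$ can then be listed in $O(N/M)$ operations.

Let $\cF$ consist of the inactive cubes that are the root or a child of an active cube. Then $\#\cF\lesssim N/M$ and $\cF$ covers $[0,1)^d$. Moreover, every active cube is covered by smaller members of $\cF$.

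{\em Step 3: cutting.} Let $Q\in\cF$, and put $s=s(Q)$, $\delta=2^{-q}s$, and $X=Z\cap5Q$. Since $Q$ is inactive, the cubes of side $s/64$ that meet $X$ lie in a box of side $s/32$. Let $B_t$ be $Q$ enlarged by $t\delta$ in each coordinate direction. Consider the shells $B_t\setminus B_{t-C_1}$ for integers $C_1\le t\le2^q$, where the integer $C_1=O(1)$ is fixed below.

If $q_0$ is large, at least $2^{q-1}$ shells avoid the cubes just mentioned. By $(*)$ these shells together contain $\lesssim M$ barycenters, and each barycenter lies in at most $C_1$ shells. Choose the shell with the fewest barycenters, and write $B_Q$ for the corresponding $B_t$. This shell has $\lesssim2^{-q}M=2^{dq}$ barycenters.

Put into $\widetilde\cS_q$ every element whose barycenter lies in the chosen shell. Also put in every element whose barycenter is the only one in some cube of side $\delta$ inside $3Q$. This adds $\lesssim2^{dq}$ elements. It takes $O(2^{dq})$ operations, because only cubes of side at least $\delta$ have to be inspected. Summing over $\cF$ gives the stated size and cost.

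Suppose $T$ and $T'$ touch, with $x_T\in B_Q$ and $x_{T'}\notin B_Q$. If $x_T$ is not alone in its cube of side $\delta$, then \eqref{eq:bary} gives $|x_T-x_{T'}|\le C_1\delta$ for a suitable $C_1$, so $x_T$ lies in the shell. In either case $T\in\widetilde\cS_q$. Thus each component of $\cT\setminus\widetilde\cS_q$ has either all or none of its barycenters in $B_Q$.

{\em Step 4: size of the components.} Given a component, take a smallest $Q\in\cF$ such that $B_Q$ contains its barycenters. They lie in $3Q$, and they avoid all smaller members of $\cF$. If $\#X\le1$, then $(*)$ gives the bound. Otherwise let $s'\le s/32$ be the least power of two that is at least the diameter of $X$ in the maximum norm. At most $2^d$ cubes of side $s'$ meet $X$, and each of them is active. They are covered by smaller members of $\cF$, so the component avoids them. Again $(*)$ applies.
\end{proof}

\subsection{Local Sparsification}

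We use two published results, stated in a weakened form. For a spanning tree of a graph and an edge $e$, let $P_e$ be the tree path joining the endpoints of $e$.

\begin{theorem}\label{thm:cited}
For every $\eta>0$ there are a constant $C_\eta$ and deterministic algorithms that do the following. They take at most $C_\eta m\bar m^\eta$ operations on a graph $G$ with $m\le\bar m$ edges and no isolated vertices.
\begin{enumerate}
\item[(a)] {\rm(Elkin, Emek, Spielman, and Teng~\cite{EEST}.)} If $G$ is connected, compute a spanning tree with $\sum_ew_e\sum_{g\in P_e}w_g^{-1}\le C_\eta m\bar m^\eta$.
\item[(b)] {\rm(Chuzhoy, Gao, Li, Nanongkai, Peng, and Saranurak~\cite{CGL}.)} If $G$ has $j$ vertices and integer weights at most $\bar m$, compute a graph $\widetilde G$ on the same vertices with $|\widetilde G|\le C_\eta j\bar m^\eta$ and $G\preceq\widetilde G\preceq C_\eta\bar m^\eta G$.
\end{enumerate}
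\end{theorem}

The next lemma is a deterministic version, with prescribed terminal vertices, of the $j$-tree sparsifiers of~\cite{CPW}. These go back to Madry~\cite{Ma}.

\begin{lemma}[Core and Forest]\label{lem:jtree}
For every $\eta>0$ there is $C_\eta$ with the following property. Let $G$ be a connected graph with $1\le m\le\bar m$ edges, let $Y$ be a nonempty set of its vertices, and let $\Lambda\ge1$. Put $\sigma=C_\eta\bar m^\eta$. In at most $\sigma m$ operations one can compute a vertex set $U\supset Y$, a graph $G'$ on $U$, and a weighted forest $F$ on the vertices of $G$ such that
\[
|G'|\le\sigma(\#Y+m/\Lambda),\qquad G\preceq G'+F\preceq\sigma\Lambda G .
\]
Every tree of $F$ contains exactly one vertex of $U$, its root, and has height at most $\Lambda$.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:cited} with $\eta/4$ in place of $\eta$. All other steps use sorting and standard tree operations, and cost $m$ times a power of $\log(2m)$.

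{\em Step 1: marking.} Take the tree of Theorem~\ref{thm:cited}(a), rooted in $Y$. For a tree edge $g$ put $c_g=\sum_{e:\,g\in P_e}w_e$, and call $c_g/w_g\ge1$ its {\em load}. The total load is the sum bounded in (a).

Mark $Y$ and the endpoints of all edges with load above $\Lambda/2$. Then, working from the leaves upward, mark a vertex when the edges reachable downward from it, without passing a marked vertex, have total load above $\Lambda/2$. Finally mark all lowest common ancestors of marked vertices, which at most doubles their number. The marked set $U$ satisfies
\[
\#U\lesssim\#Y+C_{\eta/4}\,\bar m^{\eta/4}m/\Lambda .
\]
Cutting at $U$ splits the edges of the tree into subtrees, which we call {\em branches}. Each branch has one or two marked vertices. It is either a single edge with both ends marked, or it has total load at most $\Lambda$.

In a branch with two marked vertices, call the path between them the {\em spine}, and delete an edge $g_*$ of the spine with least $c_g$. Unless the branch is a single edge,
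\begin{equation}\label{eq:spine}
c_{g_*}\sum_{g\in\text{spine}}w_g^{-1}\le\Lambda .
\end{equation}
The remaining edges form a forest $F_0\preceq G$ with roots $U$. Its height is at most $\Lambda$, since every load is at least $1$. Let $r(u)$ be the root of $u$. Let $G''$ have an edge $r(u)r(v)$ of weight $w_e$ for each edge $e=uv$ of $G$ with $r(u)\ne r(v)$.

{\em Step 2: comparison.} We claim that
\begin{equation}\label{eq:route}
\sum_{r(u)=r(v)}w_e(x_u-x_v)^2
+\sum_{r(u)\ne r(v)}w_e\big[(x_u-x_{r(u)})^2+(x_v-x_{r(v)})^2\big]\lesssim\Lambda F_0(x),
\end{equation}
where the sums run over the edges $e=uv$ of $G$. Let $F_b$ be the part of $F_0$ in a branch $b$. If a path $P$ lies in $F_b$, the squared difference of $x$ between its ends is at most $F_b(x)\sum_{g\in P}w_g^{-1}$.

If $r(u)=r(v)$, then $P_e$ consists of at most two such paths. Now let $r(u)\ne r(v)$, with $u$ an unmarked vertex of the branch $b$. Either the path from $u$ to $r(u)$ is part of $P_e$, or $P_e$ passes through the deleted edge $g_*$ of $b$. In the second case we go from $u$ to $g_*$ along $P_e$, and then to $r(u)$ along the spine.

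After multiplication by $w_e$ and summation over $e$, the parts of the paths $P_e$ contribute a bounded multiple of $F_b(x)$ times the load of $b$. The parts of the spine contribute $\lesssim\Lambda F_b(x)$ by \eqref{eq:spine}. Summing over the branches proves \eqref{eq:route}. By the triangle inequality,
\begin{equation}\label{eq:core}
G\preceq C(G''+\Lambda F_0)\preceq C'\Lambda G .
\end{equation}

{\em Step 3: removing edges from $G''$.} We reduce to bounded weights by the usual device of contracting much heavier edges. Sort the edges into classes $E_1,E_2,\dots$. Here $\omega_i$ is the largest weight not yet classified, and $E_i$ consists of the remaining edges with weight above $\omega_i/2$. Thus $\omega_{i+1}\le\omega_i/2$. Let $\Psi$ be a maximum weight spanning tree of $G''$, and let $L\ge1$ be the least integer with $2^L\ge m^2$.

For each $i$, choose a representative vertex in every component of $E_1\cup\dots\cup E_{i-L}$. Move the endpoints of the edges of $E_i$ to their representatives, discard loops, and give each edge the weight $\omega_i$. Call the result $\Gamma_i$. A vertex $u$ is joined to its representative $\hat u$ by at most $m$ edges of $\Psi$, each of weight at least $2^{L-1}\omega_i$. Hence $\omega_i(x_u-x_{\hat u})^2\le2\Psi(x)/m$. Summing over the edges gives $G''\simeq\Psi+\sum_i\Gamma_i$.

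Let $j_i$ be the number of components of $E_1\cup\dots\cup E_i$ on $U$, with $j_i=\#U$ for $i\le0$. The graph $\Gamma_i$ has at most $2(j_{i-L}-j_i)$ non-isolated vertices. These numbers sum to at most $2L\,\#U$. After merging parallel edges, $\Gamma_i/\omega_i$ has integer weights at most $m$, so we may replace it using Theorem~\ref{thm:cited}(b). We insert the result into \eqref{eq:core}, and take $G'$ and $F$ to be suitable constant multiples of the new core and of $\Lambda F_0$.
\end{proof}

\subsection{The Chain of Graphs}

Given $\beta\in(0,1]$, $\rho_0>1$, and $\nu_0\ge N+|G_0|$, define
\begin{equation}\label{eq:param}
\rho_{k+1}=\rho_k^{1+\beta},\qquad\nu_{k+1}=\nu_k/\rho_k,
\qquad\text{so that}\qquad\prod_{j<k}\rho_j=(\rho_k/\rho_0)^{1/\beta}.
\end{equation}
Let $k_*$ be the first index with $\nu_{k_*}\le\rho_{k_*}^2$. Then $\nu_{k+1}>\rho_k$ for $k<k_*$.

A forest is {\em pendant} on a graph if each of its trees has exactly one vertex in that graph.

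\begin{lemma}[Chain]\label{lem:chain}
Fix $\beta$, and let $\rho_0$ be sufficiently large, depending only on $\beta$, $d$, the degree, and $c_1$. In $C(\beta,\rho_0)\nu_0$ operations one can compute connected graphs $G_k$ containing $o$, and forests $F_k$, such that for $0\le k<k_*$,
\begin{equation}\label{eq:chain}
|G_{k+1}|\le\nu_{k+1},\qquad G_k\preceq G_{k+1}+F_k\preceq\rho_k^{13/10}G_k .
\end{equation}
The forest $F_k$ is pendant on $G_{k+1}$ and has height at most $\rho_k^{6/5}$. The graph $G_{k+1}+F_k$ has the same vertices as $G_k$.
\end{lemma}

\begin{proof}
We assume $\rho_0^\beta\ge2$, so that $\rho_{k+1}\ge2\rho_k$. For $1\le k\le k_*$ let $q_k$ be the least integer with $2^{q_k}\ge\rho_k^{1+1/\beta}$, and put $\cS_k=\bigcup_{k\le j\le k_*}\widetilde\cS_{q_j}$. By Lemma~\ref{lem:sep} and \eqref{eq:param}, $\#\cS_k\lesssim\nu_k/\rho_k$.

The {\em pieces} of level $k\ge1$ are the components of $\cT\setminus\cS_k$ and the single elements of $\cS_k$. The pieces of level $0$ are all single elements. These partitions are nested, and a piece of level $k$ has $\lesssim M_k:=2^{(d+1)q_k}$ elements.

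A node shared by two pieces of level $k\ge1$ belongs to an element of $\cS_k$. Since the mesh is connected and each element touches $O(1)$ others, the number of pieces is $\lesssim1+\#\cS_k$. The same bound holds for the number of incidences between pieces and shared nodes. Level $1$ is computed in $O(N)$ operations. Level $k+1$ is computed from the adjacency graph of level $k$ in $O(1+\#\cS_k)$ operations.

We construct $G_k$ as a sum of simple graphs, one for each piece of level $k$, each using only $o$ and nodes of that piece. This holds for $G_0$. Given $G_k$, add up the graphs belonging to each piece of level $k+1$. Each sum has at most $\bar m\lesssim M_{k+1}^3$ edges, and $M_{k+1}\le\rho_k^{C(\beta,d)}$. Choose $\eta$ depending only on $\beta$ and $d$, and then $\rho_0$, so that $\sigma\le\rho_k^{1/10}$ in Lemma~\ref{lem:jtree} for every $k$.

Call a vertex a terminal if it is $o$ or if it occurs in two of these sums. Since $G_k$ is connected, every connected component of every sum contains a terminal. Apply Lemma~\ref{lem:jtree} to each component, with its terminals as $Y$ and with $\Lambda=\rho_k^{6/5}$. Let $G_{k+1}$ and $F_k$ be the sums of the resulting cores and forests, merging parallel edges within each piece.

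All shared vertices are roots, so $F_k$ is pendant on $G_{k+1}$. The inequalities between the forms add up, and they show that $G_{k+1}$ is connected. Since $1+\#\cS_{k+1}\lesssim\nu_{k+1}/\rho_k$, we have
\[
|G_{k+1}|\le\rho_k^{1/10}\big(C\nu_{k+1}\rho_k^{-1}+\nu_k\rho_k^{-6/5}\big)\le\nu_{k+1}
\]
for large $\rho_0$. The total cost is $\lesssim\nu_0+\sum_k\rho_k^{1/10}\nu_k\le C(\beta,\rho_0)\nu_0$ by \eqref{eq:param}.
\end{proof}

\section{Complexity of the Nonlinear Solver}
\label{sec:solver}

The solver rests on three reductions. The first changes the matrix, the second changes the atoms, and the third removes unknowns. Each is expressed in terms of the gap \eqref{eq:gap}.

\subsection{A Preconditioning Lemma}

We use the accelerated proximal gradient method with inexact steps (cf.~\cite{SLB,CPW}). We include the proof because every inner problem needs an initial certificate, and because a certificate must be returned.

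\begin{lemma}[Preconditioning]\label{lem:precond}
Let $A\preceq B\preceq\theta A$ with $\theta\ge2$. A halving step for $(A,f,\varphi)$ can be performed by $O(\sqrt\theta\log^2\theta)$ halving steps for problems $(B,f',\varphi)$, together with $O(\sqrt\theta\log\theta)$ vector operations and multiplications by $A$ and $B$.
\end{lemma}

\begin{proof}
Let $(x^0,\ell^0)$ and $\Delta$ be the input. Put $\omega=\theta^{-1/2}$ and $\xi=c_0\theta^{-3}\Delta$, where $c_0$ is a small absolute constant. The function
\[
E_y(x)=E(x)+\tfrac12(x-y)^T(B-A)(x-y)
\]
is, up to a constant, the energy of the problem $(B,f+(B-A)y,\varphi)$. Starting with $z^0=x^0$, set $y^j=(x^j+\omega z^j)/(1+\omega)$. Compute a pair $(x^{j+1},\ell^{j+1})$ with gap at most $\xi$ for $E_{y^j}$, and set $z^{j+1}=x^j+(x^{j+1}-x^j)/\omega$. Define
\[
V_j=E(x^j)-E(x^*)+\tfrac12\omega^2|z^j-x^*|_B^2 .
\]
By \eqref{eq:errbound}, $V_0\le2\Delta$.

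Let $\hat x$ be the exact minimizer of $E_{y^j}$. Put $\hat z=x^j+(\hat x-x^j)/\omega$ and $w=(1-\omega)x^j+\omega x^*$. Then $w-\hat x=\omega(x^*-\hat z)$, and
\[
w-y^j=\omega\,\frac{(x^*-z^j)+\omega(x^*-x^j)}{1+\omega}.
\]
Using $A\succeq\omega^2B$ and convexity, we obtain
\begin{align*}
E(x^{j+1})&\le E_{y^j}(\hat x)+\xi\le E(w)+\tfrac12(1-\omega^2)|w-y^j|_B^2-\tfrac12\omega^2|x^*-\hat z|_B^2+\xi,\\
E(w)&\le(1-\omega)E(x^j)+\omega E(x^*)-\tfrac12\omega^3(1-\omega)|x^j-x^*|_B^2,\\
(1-\omega^2)|w-y^j|_B^2&\le\omega^2(1-\omega)\big(|x^*-z^j|_B^2+\omega|x^*-x^j|_B^2\big).
\end{align*}
Together these give
\[
E(x^{j+1})-E(x^*)+\tfrac12\omega^2|\hat z-x^*|_B^2\le(1-\omega)V_j+\xi .
\]
Also $\omega|z^{j+1}-\hat z|_B=|x^{j+1}-\hat x|_B\le\sqrt{2\xi}$. Hence $\sqrt{V_{j+1}}\le(1-\omega/2)\sqrt{V_j}+2\sqrt\xi$, and therefore
\begin{equation}\label{eq:lyap}
\sqrt{V_j}\le(1-\omega/2)^j\sqrt{2\Delta}+4\sqrt{\theta\xi}.
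\end{equation}

Both $|x^j-x^*|_A^2$ and $|y^j-x^*|_A^2$ are $\lesssim V_j\lesssim\Delta$. Note that $|(B-A)v|_{B^{-1}}\le|v|_B$ for all $v$. By \eqref{eq:gap}, the original pair $(x^0,\ell^0)$ thus has gap at most $2\Delta+|x^0-y^j|_B^2\lesssim\theta\Delta$ for $E_{y^j}$. Starting from this pair, each inner problem needs $O(\log\theta)$ halving steps.

After $O(\sqrt\theta\log\theta)$ iterations, \eqref{eq:lyap} gives $V_j,V_{j+1}\le25\theta\xi$. Then $|x^{j+1}-y^j|_B^2\lesssim\theta^2\xi$. The bound on the inner gap yields $\sum_i(\varphi_i-\ell_i^{j+1})(x^{j+1}_{(i)})\le\xi$ and
\[
|Ax^{j+1}-f+\lambda^{j+1}|_{A^{-1}}\le\sqrt\theta\big(\sqrt{2\xi}+|x^{j+1}-y^j|_B\big).
\]
So the gap of $(x^{j+1},\ell^{j+1})$ for $E$ is $\lesssim\theta^3\xi=c_0\Delta$. This is at most $\Delta/2$ if $c_0$ is small.
\end{proof}

\subsection{A Tabulation Lemma}

A table is accurate only on its interval $J$, and we do not know in advance which components of the solution leave these intervals. We find out by computing an approximate upper bound and an approximate lower bound for the solution. The idea of pruning with a trial solution is reminiscent of~\cite{KKT}. Here the matrix is that of a graph, so no angle condition on the mesh is involved.

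\begin{lemma}[Tabulation]\label{lem:tab}
Let $A$ have nonpositive off-diagonal entries, let there be $n\ge1$ atoms, and let $R\ge1$ be an integer. A halving step for $(A,f,\varphi)$ can be performed by four halving steps for each of three problems $(A,f,\chi)$. In each of these, at most $60n/R$ {\em exceptional} atoms are unchanged, and all others are tables with parameter $R$, possibly restricted to a half line. The additional work is one table and one evaluation per atom, and $O(1)$ vector operations.
\end{lemma}

\begin{proof}
Let $(x,\ell)$ and $\Delta$ be the input. Put $\delta=\Delta/12$ and $\tau=\delta/n$. Let $I_0$ be the set of atoms with $(\varphi_i-\ell_i)(x_{(i)})>R\tau$. For $i\notin I_0$ compute a table $(p_i,J_i)$ for $\ell_i$ at the point $x_{(i)}$. Let $p_i^+$ be $p_i$ changed to $+\infty$ on the left of $J_i$, and let $p_i^-$ be $p_i$ changed to $+\infty$ on the right of $J_i$. For $i\in I_0$ put $p_i^\pm=\varphi_i$.

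Let $E^\pm$ be the energies with atoms $p_i^\pm$. For both of them $(x,\ell)$ is a certified pair with gap at most $\Delta$. Four halving steps give vectors $y^\pm$ with
\[
E^\pm(y^\pm)\le\min E^\pm+\delta\le D(\ell)+2\Delta .
\]
Let $I_1$ consist of $I_0$ and all $i\notin I_0$ for which $y^+_{(i)}$ or $y^-_{(i)}$ lies outside $J_i$. By (T2), each of the latter atoms contributes at least $R\tau$ to \eqref{eq:gap} for $(y^+,\ell)$ or for $(y^-,\ell)$. Each atom in $I_0$ does the same for $(x,\ell)$. Hence
\[
\#I_1\le5\Delta/(R\tau)=60n/R .
\]
Let $\widehat E$ be the energy with atoms $\chi_i=\varphi_i$ for $i\in I_1$ and $\chi_i=p_i$ otherwise. Four halving steps, again started from $(x,\ell)$, give a pair $(\hat x,\hat\ell)$ with gap at most $\delta$ for $\widehat E$.

Write $\wedge$ and $\vee$ for the componentwise minimum and maximum. We claim that, whenever $\widehat E(w)<\infty$,
\begin{equation}\label{eq:clip}
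\widehat E(w\wedge y^+)\le\widehat E(w)+2\delta,\qquad
\widehat E(w\vee y^-)\le\widehat E(w)+2\delta .
\end{equation}
By symmetry it suffices to treat $y=y^+$. The vectors $(y-w)_+$ and $(w-y)_+$ are nonnegative and have disjoint supports, so
\[
q(w\wedge y)+q(w\vee y)-q(w)-q(y)=(y-w)_+^TA(w-y)_+\le0 .
\]
Next, for each atom, with $s=y_{(i)}$ and $t=w_{(i)}$, we show that
\begin{equation}\label{eq:atomclip}
\chi_i(s\wedge t)+p_i^+(s\vee t)\le\chi_i(t)+p_i^+(s)+\tau .
\end{equation}
This is trivial if $t\le s$ or $i\in I_0$. Otherwise $s<t$, and $s$ is not to the left of $J_i$ because $E^+(y)<\infty$. So $p_i^+=p_i$ at both points, and \eqref{eq:atomclip} is trivial if $\chi_i=p_i$.

If $\chi_i=\varphi_i$, we must show that $g=\varphi_i-p_i\ge0$ satisfies $g(s)\le g(t)+\tau$. For $s\in J_i$ this follows from (T1). Otherwise $s$ lies beyond the right endpoint $b$ of $J_i$. Since $p_i(s)<\infty$, (T2) shows that $p_i$ is affine on $[b,\infty)$. Thus $g$ is convex there, and
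\[
g(s)\le\max\{g(b),g(t)\}\le g(t)+\tau .
\]
Adding \eqref{eq:atomclip} over the atoms to the inequality for $q$ gives
\[
\widehat E(w\wedge y)\le\widehat E(w)+E^+(y)-E^+(w\vee y)+n\tau ,
\]
which proves \eqref{eq:clip}.

We return $x'=(\hat x\wedge y^+)\vee y^-$ together with $\hat\ell$. For $i\notin I_1$ both $y^\pm_{(i)}$ lie in $J_i$, and therefore so does $x'_{(i)}$. By (T1) and \eqref{eq:clip},
\[
E(x')\le\widehat E(x')+\delta\le\widehat E(\hat x)+5\delta\le D(\hat\ell)+6\delta .
\]
Since $\hat\ell_i\le\chi_i\le\varphi_i$, the pair $(x',\hat\ell)$ is certified for $E$, and its gap is at most $\Delta/2$.
\end{proof}

\subsection{Elimination of Pendant Trees}

Consider a problem whose matrix is that of a connected core graph containing $o$, together with a pendant forest. The {\em items} of the problem are its atoms and its vertices outside the core. The parent of an atom is the vertex to which it is attached. The parent of a vertex is the next vertex on the way to the core. A {\em group} consists of some items with a common parent $z$, together with all their descendants.

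For a group, let $g(t)$ be the minimum, over the values at its vertices, of all terms of the energy that belong to the group, when $x_z=t$. These terms include the edges that join the group to $z$. To {\em eliminate} the group is to replace it by the single atom $g$ at $z$. This is the vertex elimination of~\cite{CPW}, to which we add the transfer of certificates.

\begin{lemma}[Elimination]\label{lem:elim}
Suppose a group has $S$ items, its atoms are piecewise affine with at most $b$ pieces, and $E\not\equiv+\infty$. Then $g$ is closed, convex, and piecewise quadratic with $O(Sb)$ pieces. Certified pairs can be transferred in both directions between the original and the reduced problem without increasing the gap. Computing $g$ and performing each transfer take $O(S^2b)$ operations. If $z=o$, the group is an independent problem, which is solved with gap zero at the same cost.
\end{lemma}

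\begin{proof}
The function $g$ is computed from the leaves upward by adding functions and by the operation
\[
\phi\mapsto\min_s\big[\phi(s)+\tfrac12w(s-\cdot)^2\big].
\]
Represent each function by one value and by the graph of its subdifferential, which is a monotone polygonal curve. The number of corners is subadditive under addition. The second operation acts on the curve by the shear $(s,\lambda)\mapsto(s+\lambda/w,\lambda)$. This gives the bounds on the number of pieces and on the cost.

Let $g_\ell$ be defined like $g$, with each atom of the group replaced by an affine minorant $\ell_i$. The edge terms are invariant under a common translation of all values, so $g_\ell$ is affine. Also $g_\ell\le g$, and the value $D$ does not change if the minorants of the group are replaced by $g_\ell$. Deleting the eliminated components of $x$ does not increase the energy. This gives the transfer to the reduced problem.

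Conversely, take a certified pair of the reduced problem, and let $\ell'\le g$ be the minorant of the new atom, with slope $\lambda$. Back substitution from $x_z$ extends $x$ with the same energy.

The piecewise quadratic function $g-\ell'$ is bounded below, so it attains its minimum at some $t_0$, and $\lambda\in\partial g(t_0)$. Perform a second back substitution, from $t_0$. At each vertex split the current subgradient among the summands. Along an edge of weight $w$, from a parent with value $t$ to a child with value $s$, pass on the subgradient $w(t-s)$. This gives a point and a subgradient for each atom. Let $\ell_i$ be the corresponding supporting line.

The computed values satisfy the optimality conditions for $g_\ell(t_0)$. Hence $g_\ell$ is the line with slope $\lambda$ through $(t_0,g(t_0))$. It follows that $g_\ell\ge\ell'$, and $D$ does not decrease. If $z=o$, we perform a single back substitution from $t_0=0$, which gives gap zero.
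\end{proof}

\subsection{The Main Complexity Result}

\begin{theorem}[Linear Complexity]\label{thm:main}
Let Assumptions A1, A2, and A3 hold for the problem \eqref{eq:energy} with $N$ elements and $n$ atoms. There is a deterministic algorithm that maps any certified pair $(x,\ell)$ to a certified pair $(x',\ell')$ with
\[
\Gap(x',\ell')\le\tfrac12\Gap(x,\ell).
\]
It uses at most $C(N+n)$ operations and storage locations, including all setup. The constant $C$ depends only on $d$, the polynomial degree, $c_1$, $c_2$, and $C_\varphi$. In particular, it does not depend on $\Omega$, on the numbers $\epsilon_T$ and $\mu_T$, on $f$, or on $(x,\ell)$.
\end{theorem}

\begin{proof}
Put $\nu_0=N+n+|G_0|$ and take the chain of Lemma~\ref{lem:chain}. We fix $\beta$ and $\rho_0$ in Step~3.

A {\em problem of level $k$} is one with the following properties:
\begin{enumerate}
\item Its matrix is that of $G_k$ together with a pendant forest of height at most $\sum_{j<k}\rho_j^{6/5}$.
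\item It has at most $2\nu_k$ items.
\item Each atom is either an original atom or is piecewise quadratic with $O(\rho_k^8)$ pieces.
\end{enumerate}
By A3 and Lemma~\ref{lem:tables}(a), every such atom has tables with $O(R)$ pieces, computable at a cost polynomial in $R$ and $\rho_k$. Let $W_k$ be the largest cost of a halving step for a problem of level $k$.

{\em Step 1: from level $k<k_*$ to level $k+1$.} Apply Lemma~\ref{lem:precond}, replacing $G_k$ by $G_{k+1}+F_k$ and keeping the existing forest. By \eqref{eq:chain} we may take $\theta=\rho_k^{13/10}$. The inner problems have core $G_{k+1}$ and at most $3\nu_k$ items. These items form at most $1+\sum_{j\le k}\rho_j^{6/5}\le\rho_k^2$ generations.

For each inner halving step apply Lemma~\ref{lem:tab} with $R=S=\lceil\rho_k^4\rceil$. Each of the three resulting problems has at most $180\nu_k/R$ exceptional atoms. Call an item {\em small} if it and its descendants number at most $S$ and include no exceptional atom. Items of the same generation have disjoint sets of descendants. So the number of items that are not small is at most
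\[
\rho_k^2\,(3\nu_k/S+180\nu_k/R)\lesssim\nu_k/\rho_k^2 .
\]
Consider the small items whose parent is a core vertex or is not small. For each such parent, collect them with their descendants into groups of at most $2S$ items, so that all groups but one have at least $S$ items. Eliminate all these groups by Lemma~\ref{lem:elim}.

The graph $G_{k+1}$ is connected, so it has at most $\nu_{k+1}$ vertices other than $o$. The remaining items are those that were not small, and one atom for each group not attached to $o$. Their number is at most
\[
\nu_{k+1}+3\nu_k/S+C\nu_k/\rho_k^2\le2\nu_{k+1}
\]
for large $\rho_0$. The new atoms have $O(SR)=O(\rho_k^8)$ pieces. This bound does not accumulate over the levels, because only fresh tables are eliminated. The reduced problem is therefore of level $k+1$. We perform the four halving steps on it and transfer the result back.

The number of halving steps of level $k+1$ is $O(\rho_k^{13/20}\log^2\rho_k)$, which is at most $\rho_k^{3/4}$ for large $\rho_0$. All other work is polynomial in $\rho_k$ per item or edge. Thus there is an absolute exponent $\gamma\ge1$, independent of $\beta$ and $\rho_0$, such that
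\begin{equation}\label{eq:rec}
W_k\le C\nu_k\rho_k^\gamma+\rho_k^{3/4}W_{k+1}.
\end{equation}

{\em Step 2: the last level.} Let $k=k_*$, so that $m=|G_k|\le\nu_k\le\rho_k^2$. A maximum weight spanning tree $\Psi$ of $G_k$ satisfies $G_k\preceq m^2\Psi\preceq m^2G_k$. Use $m^2\Psi$ in Lemma~\ref{lem:precond}. The inner problems then consist of a forest pendant on $o$. Apply Lemma~\ref{lem:tab} with an integer $R\simeq\nu_k$ larger than $120\nu_k$, so that no atom is exceptional. Lemma~\ref{lem:elim} solves the three resulting problems exactly. The cost is polynomial in $\rho_k$, and $\nu_k\ge1$. After increasing $\gamma$ if necessary, we have $W_{k_*}\le C\nu_{k_*}\rho_{k_*}^\gamma$.

{\em Step 3: summation.} Set $\beta=1/(4\gamma+4)$. Then fix $\rho_0$ so large that Lemma~\ref{lem:chain} and the estimates above hold. By \eqref{eq:rec} and \eqref{eq:param},
\[
W_0\le C\sum_{k\le k_*}\nu_k\rho_k^\gamma\prod_{j<k}\rho_j^{3/4}
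=C\nu_0\sum_{k\le k_*}\rho_k^\gamma\Big(\frac{\rho_0}{\rho_k}\Big)^{\gamma+1}
\le2C\rho_0^\gamma\,\nu_0 .
\]
By \eqref{eq:G0} and Lemma~\ref{lem:precond}, a halving step for the original problem requires $O(1)$ halving steps of level $0$. It therefore costs $O(N+n)$ operations. The storage used is bounded by a constant times the number of operations.

{\em Step 4: finding $\Delta$.} It remains to estimate the gap of the input. If a problem has no atoms, elimination produces affine functions, which we absorb into $f$. Lemma~\ref{lem:tab} is then never needed, and no operation of the algorithm depends on $\Delta$. So in this case a halving step halves the true gap.

Put $r=Ax-f+\lambda$. Apply two such steps to the problem $Ay=r$, starting from $y=0$. The result satisfies $|y-A^{-1}r|_A\le\frac12|r|_{A^{-1}}$, so $|r|_{A^{-1}}\le2|y|_A\le3|r|_{A^{-1}}$. By \eqref{eq:gap}, the computable number
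\[
\Delta=2|y|_A^2+\sum_i(\varphi_i-\ell_i)(x_{(i)})
\]
lies between $\Gap(x,\ell)$ and $9\Gap(x,\ell)$. If $\Delta=0$, we return the input. Otherwise five halving steps give a gap of at most $\Delta/32\le\frac12\Gap(x,\ell)$.
\end{proof}

\subsection{Consequences for the PBE}

Let $\|v\|_a^2=a(v,v)$, and let $\|\cdot\|_*$ be the dual norm on $V_h$.

\begin{corollary}\label{cor:pbe}
Let A1 hold and let $0<\delta<1$.
\begin{enumerate}
\item[(a)] {\rm(Linear problems.)} Under A2, the system $Ax=f$ can be solved with relative error $\delta$ in the energy norm in $CN\log(2/\delta)$ operations.
\item[(b)] {\rm(Nonlinear PBE.)} Let $u_h$ solve \eqref{eq:rpbe} with linear elements and vertex quadrature, for any integrable $\epsilon>0$ and $\kappa^2\ge0$. Let $v_0\in u_D+V_h$ be any initial guess, with residual $r(v_0)$. Given the assembled system and the element means of $\epsilon$, one can compute $v$ with
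\[
\|u_h-v\|_a\le\delta\,\|r(v_0)\|_*
\]
in $CN\log(2/\delta)$ operations, where $C$ depends only on $d$ and $c_1$.
\item[(c)] {\rm(Exact integration.)} Let $\kappa$ be constant on each element, and let $a(v,w)=(\epsilon\nabla v,\nabla w)+(\kappa^2v,w)$ satisfy A2. Suppose the Galerkin solution of \eqref{eq:rpbe} satisfies $\|u_h\|_\infty\le M$, and put $K=\cosh M$. Then the error of any initial guess in $\|\cdot\|_a$ can be reduced by the factor $\delta$ in $O(K\log(2/\delta))$ iterations. Each iteration consists of one residual evaluation, with $\sinh$ continued affinely outside $[-M,M]$, and $O(N\log(2K))$ further operations.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), iterate Theorem~\ref{thm:main} from $x=0$ and use \eqref{eq:errbound}.

For (b), the atoms \eqref{eq:atoms} satisfy A3 by Lemma~\ref{lem:tables}(b), and $n\lesssim N$. Certify $v_0$ by tangents. The initial gap is $\frac12\|r(v_0)\|_*^2$, and we conclude as in (a).

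For (c), the modified nonlinearity has derivative in $[1,K]$ and leaves $u_h$ unchanged. Its residual is $r(v)=H(v-u_h)$ for a symmetric matrix $H$, depending on $v$, with $A\preceq H\preceq KA$. The update $v\mapsto v-K^{-1}A^{-1}r(v)$ contracts the error by the factor $1-1/K$, and its length is at most the error. If $A^{-1}r(v)$ is computed by (a) with relative error $1/(2K)$, the contraction factor is at most $1-1/(2K)$.
\end{proof}

A uniform bound $M$ as in (c) is established in~\cite{HMYZZ} under a sign condition on the stiffness matrix. Parts (a) and (b) need no such condition. Part (b) holds in the same way for any fixed number of ion species. By Lemma~\ref{lem:tables}(a), Theorem~\ref{thm:main} also covers obstacles and other nonsmooth terms.

The algorithm uses no refinement history, so it can serve as the \textsf{SOLVE} step on any mesh produced by an adaptive method. When the residual of the initial guess is within a fixed factor of the required tolerance, that step costs $O(N)$ operations.

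\section{Summary}
\label{sec:summary}

We have shown that the discrete nonlinear PBE can be solved in $O(N)$ operations per digit of accuracy on every shape-regular mesh. For the nodal quadrature scheme this answers the complexity question of~\cite{HMYZZ}, with a constant that is independent of all physical data and of the initial guess.

In Section~\ref{sec:chain} we used separators to confine graph sparsification to pieces of the mesh. The losses on each level are then small powers of that level's coarsening ratio, and do not involve $N$. In Section~\ref{sec:solver} we used duality and a comparison argument to make the description of the nonlinearity shrink at the same rate as the graph. The acceleration then makes the number of recursive calls grow more slowly than the problems shrink, which gives the linear bound.

We have not analyzed rounding errors or tried to obtain a practical constant. We also do not know whether the dependence on $M$ in Corollary~\ref{cor:pbe}(c) can be removed when the nonlinear term is integrated exactly.

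\end{document}
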